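\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Shift}{Shift}
\DeclareMathOperator{\initial}{in}
\newcommand{\mm}{\mathfrak m}

\begin{document}
\title{Shifting and the most singular point of the Hilbert scheme of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a field $K$, and put $S=K[x_1,\ldots,x_n]$ and $\mm=(x_1,\ldots,x_n)$. Brian\c con and Iarrobino conjectured in 1978 that, among the ideals $I$ of colength $\binom{n+k-1}{n}$, the tangent space $\Hom_S(I,S/I)$ to the Hilbert scheme is largest for $I=\mm^k$. We prove this for every $n$ and in every characteristic. More generally, let $F=S^r$ and let $U\subset F$ have the same colength as $\mm^kF$. We show that (i) $\dim_K\Ext^i_S(U,F/U)\leq\dim_K\Ext^i_S(\mm^kF,F/\mm^kF)$ for all $i$, and (ii) if $K$ is algebraically closed, $n\geq3$ and $k\geq2$, then equality for a single $i\leq n-2$ forces $U$ to be a translate of $\mm^kF$. As a consequence, we find the asymptotic size of the largest tangent space for arbitrary colength.
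\end{abstract}
\maketitle

\section*{Introduction}

Background on the Hilbert scheme of points, and many questions about its singularities, can be found in Miller and Sturmfels \cite[Chapter 18]{MS} and in Jelisiejew \cite{Jel}.

Throughout, $K$ is a field, $S=K[x_1,\ldots,x_n]$ with $n\geq2$, and $\mm=(x_1,\ldots,x_n)$. Let $F=S^r$ with $r\geq1$. For a submodule $U\subset F$ of finite colength, put
\[
\ell(U)=\dim_KF/U,\qquad \tau_i(U)=\dim_K\Ext^i_S(U,F/U).
\]
Then $\tau_0(U)$ is the dimension of the tangent space to the Quot scheme at $U$, and $\tau_1(U)$ is the dimension of the usual obstruction space. When $r=1$, the Quot scheme is the Hilbert scheme $\Hilb^\ell(\mathbb A^n)$, and $\tau_i(I)=\dim_K\Ext_S^{i+1}(S/I,S/I)$.

Brian\c con and Iarrobino \cite{BI} conjectured that
\[
\tau_0(I)\leq\tau_0(\mm^k)\qquad\text{whenever}\qquad\ell(I)=\ell(\mm^k)=\binom{n+k-1}{n}.
\]
For $n=2$ this holds because the Hilbert scheme is smooth \cite{Fog}. For $n=3$, Ramkumar and Sammartano \cite{RS} obtained the inequality up to a factor $4/3$, and Mackenzie and Rezaee \cite{MR} then proved it in full. To our knowledge the conjecture has remained open for all $n\geq4$. Its companion for other colengths, with a lexsegment ideal in place of $\mm^k$, was disproved by Sturmfels \cite{St}. See \cite{Rez} for further conjectures.

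Our main result covers all $n$, all ranks and all Ext groups. We write $\mm_p$ for the maximal ideal of a point $p\in K^n$.

\bigskip\noindent
{\bf Theorem 3.3.} {\em Let $K$ be any field, and let $U\subset F$ have colength $r\binom{n+k-1}{n}$. Then
\[
\tau_i(U)\leq\tau_i(\mm^kF)
\]
for all $i$. If $K$ is algebraically closed, $n\geq3$, $k\geq2$, and equality holds for some $0\leq i\leq n-2$, then $U=\mm_p^kF$ for some $p$.}

\bigskip\noindent
The case $r=1$, $i=0$ is the conjecture.

\bigskip\noindent
{\bf Corollary 3.4.} {\em Let $K$ be any field, and let $I\subset S$ have colength $\binom{n+k-1}{n}$. Then
\[
\dim_K\Hom_S(I,S/I)\leq\binom{n+k-1}{n-1}\binom{n+k-2}{n-1},
\]
and equality holds for $I=\mm^k$.}

\bigskip

The plan of the proof comes from the work of Murai and Hibi \cite[Section 2]{MH} on Betti numbers of shifted complexes. They realize a combinatorial shift as the special member of a one-parameter family whose other members differ only by a change of coordinates. Ranks can only drop at the special member, since minors are polynomials in the parameter. Once the ideal is shifted, they compare homological invariants by counting monomials in the first $s$ variables. We treat the numbers $\tau_i$ in the same way.

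Other ingredients also have predecessors. Reducing the conjecture to Borel-fixed ideals by semicontinuity is standard. Splitting the tangent space by the signs of its weights, and slicing an ideal by the powers of one variable, are used by Haiman \cite{Hai} for $n=2$ and in \cite{RS,MR} for $n=3$. What we add is Corollary \ref{step}, an inequality between $\tau_i(U)$ and $\tau_i(U:x_n)$ which holds for every $n$ and is exact for $\mm^k$. It allows us to shift again after each slice is removed, and this is why the characteristic plays no role.

Section 1 sets up shifting for submodules and bounds the monomial counts. Section 2 compares $U$ with $U:x_n$, and Section 3 proves Theorem \ref{main}. Section 4 turns to the remaining colengths. There we do not determine the maximum of $\tau_0$ in general. We find its asymptotic size (Corollary \ref{asymptotic}), and its exact value at $\binom{n+k-1}{n}+1$, where a maximizer need not be supported at one point (Theorem \ref{plusone}).

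\section{Shifting of submodules}

Neither $\ell(U)$ nor $\tau_i(U)$ changes under extension of the base field. We therefore assume from now on that $K$ is algebraically closed.

Let $e_1,\ldots,e_r$ be the standard basis of $F$. A {\em monomial} of $F$ is an element $x^\alpha e_\rho$, and its degree is $|\alpha|$. We call $U\subset F$ {\em punctual} if $F/U$ has finite length and is supported at the origin. In that case $\mm^{\ell(U)}F\subset U$.

A punctual submodule $U$ generated by monomials is {\em shifted} if
\[
x_b^cv\in U\quad\Longrightarrow\quad x_a^cv\in U
\]
for all $a<b$, all $c\geq1$, and all monomials $v$ of $F$ not divisible by $x_b$. This is weaker than being strongly stable.

Fix a colength $\ell$ and an integer $B>\max\{\ell,r\}$. Give the monomials the weights
\[
w(x^\alpha e_\rho)=B^{n+1}|\alpha|+\sum_{j=1}^n\alpha_jB^j+\rho.
\]
Among monomials of degree $<\ell$ the weights are distinct, and smaller degree implies smaller weight. Identify $F/\mm^\ell F$ with the span of these monomials. The {\em initial monomial} of a nonzero element of this span is its monomial of least weight. If $U$ is punctual of colength $\ell$, let $\initial(U)$ be spanned by $\mm^\ell F$ and the initial monomials of the nonzero elements of $U/\mm^\ell F$.

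\begin{Lemma}\label{degeneration}
Let $U$ be punctual. Then $\initial(U)$ is a monomial submodule of the same colength, and $\tau_i(U)\leq\tau_i(\initial(U))$ for all $i$. If $\initial(U)=\mm^kF$, then $U=\mm^kF$.
\end{Lemma}

\begin{proof}
The space $U/\mm^\ell F$ has an echelon basis $v+\sum_uc_{vu}u$. Here $v$ runs over the initial monomials, and $u$ over the other monomials of degree $<\ell$ with $w(u)>w(v)$. Let $\mathcal U\subset F[t]$ be the $K[t]$-span of $\mm^\ell F$ and the elements
\[
v+\sum_uc_{vu}\,t^{w(u)-w(v)}u.
\]
Then $\mathcal M=F[t]/\mathcal U$ is free of rank $\ell$ over $K[t]$. After $t$ is inverted, $\mathcal U$ is the image of $U[t,t^{-1}]$ under a rescaling of the $x_j$ and $e_\rho$ by powers of $t$. As $\mathcal M$ has no $t$-torsion, $\mathcal U$ is an $S[t]$-submodule. Its fibre at $t=0$ is $\initial(U)$, and every other fibre is a rescaling of $U$.

Resolve $\mathcal U$ by a complex $P$ of finitely generated free $S[t]$-modules. By flatness over $K[t]$, the complex $P$ specializes to a resolution of each fibre. So $\Hom_{S[t]}(P,\mathcal M)$ is a complex of finite free $K[t]$-modules whose specializations compute the numbers $\tau_i$ of the fibres. For each of the two differentials adjacent to position $i$, choose a largest minor that is nonzero at $t=0$. Both minors are also nonzero at some $t\neq0$. This gives the inequality.

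If $\initial(U)=\mm^kF$, then no element of $U$ has a term of degree $<k$. Thus $U\subset\mm^kF$, and the two colengths agree.
\end{proof}

For $a<b$, let $\lambda_{ab}$ send $x_b$ to $x_b+x_a$ and fix the other variables and the $e_\rho$. For a punctual monomial submodule $U$, put
\[
\Shift_{ab}(U)=\initial(\lambda_{ab}(U)).
\]
This is the counterpart of the description of combinatorial shifting in \cite[Lemma 2.5]{MH}.

\begin{Lemma}\label{shifting}
For each punctual $U$ there is a shifted $U^c$ with $\ell(U^c)=\ell(U)$ and $\tau_i(U)\leq\tau_i(U^c)$ for all $i$, such that $U^c=\mm^kF$ only if $U=\mm^kF$.
\end{Lemma}

\begin{proof}
Let $V$ be a punctual monomial submodule of colength $\ell$. For any $c$, the span of the monomials of degree $<\ell$ and weight $\leq c$ is stable under $\lambda_{ab}$. Hence $\Shift_{ab}(V)$ contains at least as many of these monomials as $V$ does. It follows that, unless $\Shift_{ab}(V)=V$, the total weight of the monomials of degree $<\ell$ in the submodule strictly decreases.

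Starting from $\initial(U)$, finitely many shifts therefore lead to a submodule $U^c$ fixed by every $\Shift_{ab}$. Suppose that $x_b^cv\in U^c$ has degree $<\ell$ and $x_b\nmid v$. The initial monomial of $(x_b+x_a)^cv$ is $x_a^cv$, so $x_a^cv\in U^c$. Monomials of degree $\geq\ell$ lie in $U^c$ anyway. Thus $U^c$ is shifted. The other claims follow from Lemma \ref{degeneration}, since $\lambda_{ab}$ preserves $\tau_i$ and fixes $\mm^kF$.
\end{proof}

Let $U$ be a punctual monomial submodule. The monomials outside $U$ are called {\em standard}. For $1\leq s\leq n$, let $\ell_s(U)$ be the number of standard monomials that involve only $x_1,\ldots,x_s$. By convention $\ell_0(U)=r$.

For $s\geq1$ and an integer $k\geq0$, let
\[
N_s(k)=\binom{s+k-1}{s}
\]
be the number of monomials of degree $<k$ in $s$ variables. Extend $N_s$ to the real numbers $\kappa\geq0$ by linear interpolation between consecutive integers. It is then an increasing bijection of $[0,\infty)$. Put $N_0=1$. For integers $k\geq1$ and $s\geq1$ one has
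\begin{equation}\label{pascal}
N_s(k)-N_s(k-1)=N_{s-1}(k).
\end{equation}

The next lemma is a linear form of Green's restriction theorem \cite{Green}.

\begin{Lemma}\label{count}
Let $U$ be shifted. Let $d_e$ be the number of standard monomials of degree $e$, and let $d'_e$ of them be free of $x_n$. Then
\[
d'_e\leq\frac{n-1}{n-1+e}\,d_e.
\]
\end{Lemma}

\begin{proof}
Consider the triples $(v,a,c)$ in which $v$ is a standard monomial of degree $e$ free of $x_n$, $a<n$, $c\geq1$ and $x_a^c\mid v$. There are $ed'_e$ of them. Since $U$ is shifted, $vx_n^c/x_a^c$ is standard. This monomial is divisible by $x_n$, and together with $a$ it determines the triple. Hence $ed'_e\leq(n-1)(d_e-d'_e)$.
\end{proof}

\begin{Corollary}\label{sections}
Let $U$ be shifted with $\ell(U)\leq rN_n(\kappa)$. Then
\[
\ell_s(U)\leq rN_s(\kappa)\qquad(0\leq s\leq n).
\]
If $\kappa=k$ is an integer and $U\neq\mm^kF$, the inequality is strict for $1\leq s\leq n-1$.
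\end{Corollary}

\begin{proof}
Write $\kappa=k+u$ with $k$ an integer and $0\leq u<1$. Let $h_s(e)$ be the number of monomials of degree $e$ in $s$ variables. The numbers
\[
c_e=\frac{h_{n-1}(e)}{h_n(e)}=\frac{n-1}{n-1+e}
\]
are strictly decreasing, and $0\leq d_e\leq rh_n(e)$. By Lemma \ref{count},
\begin{align*}
\ell_{n-1}(U)&\leq c_k\ell(U)+\sum_e(c_e-c_k)d_e\\
&\leq rc_kN_n(\kappa)+r\sum_{e<k}(c_e-c_k)h_n(e)=rN_{n-1}(\kappa).
\end{align*}
The submodule $U\cap K[x_1,\ldots,x_{n-1}]^r$ is shifted of colength $\ell_{n-1}(U)$. So the other inequalities follow by descending on the number of variables.

Let $\kappa=k$. Equality in the display forces $d_e=rh_n(e)$ for all $e<k$, and hence $U=\mm^kF$. In every other case $\ell_{n-1}(U)=rN_{n-1}(\kappa')$ for some $\kappa'<k$. Then $\ell_s(U)\leq rN_s(\kappa')<rN_s(k)$ for $1\leq s\leq n-1$.
\end{proof}

\section{Ext groups of $U$ and $U:x_n$}

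In this section $U\subset F$ is a punctual monomial submodule, not necessarily shifted. Put $z=x_n$, $R=K[x_1,\ldots,x_{n-1}]$ and $G=R^r$, and write
\[
U=\bigoplus_{j\geq0}U_jz^j,\qquad U_0\subset U_1\subset\cdots\subset G.
\]
Set $M=F/U$, $M_j=G/U_j$ and $W_j=U_{j+1}/U_j$. Set also $U'=U:z$ and $M'=F/U'$. Since $U_j=G$ for large $j$,
\begin{equation}\label{lengths}
\sum_j\dim_KW_j=\dim_KM_0=\ell_{n-1}(U)=\ell(U)-\ell(U').
\end{equation}
As $R$-modules,
\begin{equation}\label{modz}
U/zU=U_0\oplus\bigoplus_{j\geq0}W_jz^{j+1}.
\end{equation}

All these modules are graded both by total degree and by the degree in $z$. Subscripts on Ext groups refer to the degree in $z$. Define
\[
X^i=\bigoplus_{j\geq0}\Ext^i_R(U_0,W_jz^j),\qquad
Y^i=\bigoplus_{j\geq0}\Ext^i_R(W_jz^{j+1},M_0).
\]
The powers of $z$ here only record degrees.

\begin{Lemma}\label{sequences}
There are long exact sequences, preserving total degree,
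\begin{gather*}
\cdots\to X^i\to\Ext^i_S(U,M)_{\geq0}\to\Ext^i_S(U',M')_{\geq0}\to X^{i+1}\to\cdots,\\
\cdots\to Y^{i-1}\to\Ext^i_S(U',M')_{<0}\to\Ext^i_S(U,M)_{<0}\to Y^i\to\cdots.
\end{gather*}
\end{Lemma}

\begin{proof}
Put $U_+=U\cap zF$ and $M_+=zM$, and regard $U_0$ and $M_0$ as $S$-modules killed by $z$. There are exact sequences
\[
0\to U_+\to U\to U_0\to0,\qquad 0\to M_+\to M\to M_0\to0.
\]
Multiplication by $z$ identifies $U'$ with $U_+$ and $M'$ with $M_+$, with the same shift of degrees. Hence $\Ext^i_S(U_+,M_+)=\Ext^i_S(U',M')$ with both gradings.

Let $P$ be a graded free resolution of $U_0$ over $R$. The mapping cone $Q$ of multiplication by $z$ on $P\otimes_RS$ is a free resolution of $U_0$ over $S$. Its generators have $z$-degrees $0$ and $1$.

{\em Degrees $\delta\geq0$.} The module $U_+$ has a free resolution with all generators in $z$-degrees $\geq1$, while $M_0$ lies in $z$-degree $0$. So $\Ext^i_S(U_+,M_0)_\delta=0$ for all $i$, and
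\[
\Ext^i_S(U_+,M)_\delta\cong\Ext^i_S(U_+,M_+)_\delta.
\]
The complex $\Hom_S(Q,M)_\delta$ is the total complex of the map
\[
\Hom_R(P,M_\delta)\to\Hom_R(P,M_{\delta+1}).
\]
This map is surjective with kernel $\Hom_R(P,W_\delta)$. Thus $\Ext^i_S(U_0,M)_\delta\cong\Ext^i_R(U_0,W_\delta)$. Applying $\Hom_S(-,M)$ to $0\to U_+\to U\to U_0\to0$ now gives the first sequence.

{\em Degrees $\delta<0$.} Since $M_+$ lies in $z$-degrees $\geq1$, we have $\Hom_S(Q,M_+)_\delta=0$. Therefore
\[
\Ext^i_S(U,M_+)_\delta\cong\Ext^i_S(U_+,M_+)_\delta.
\]
The element $z$ is regular on $S$ and on $U$, and it kills $M_0$. So $\Ext^i_S(U,M_0)\cong\Ext^i_R(U/zU,M_0)$. By \eqref{modz}, the part of this group in negative $z$-degrees is $Y^i$. Applying $\Hom_S(U,-)$ to $0\to M_+\to M\to M_0\to0$ gives the second sequence.
\end{proof}

Write $\beta_j(L)=\dim_K\Tor_j(K,L)$, computed over the polynomial ring over which $L$ is defined. The following estimate is well known; compare \cite{EK,Valla} and \cite[Lemma 2.8]{MH}.

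\begin{Lemma}\label{betti}
Let $V$ be a punctual monomial submodule of $H=K[x_1,\ldots,x_m]^r$, where $m\geq1$. For all $j\geq0$,
\[
\beta_{j+1}(H/V)\leq\beta_j(V)\leq\sum_{s=0}^{m-1}\binom sj\ell_s(V).
\]
If $V=(x_1,\ldots,x_m)^kH$ with $k\geq1$, then both inequalities are equalities and $V$ has a linear resolution.
\end{Lemma}

\begin{proof}
The first inequality comes from $0\to V\to H\to H/V\to0$. It is an equality when $V\subset(x_1,\ldots,x_m)H$.

For the second we use induction on $m$. If $m=1$, then $V$ is free of rank $r$. Let $m>1$. The graded Betti numbers of $V$ are those of $V/x_mV$ over $K[x_1,\ldots,x_{m-1}]$. By \eqref{lengths} and \eqref{modz}, this module is the direct sum of $V_0$ and a module of length $\ell_{m-1}(V)$. The latter has a composition series with factors $K$, so its $j$th Betti number is at most $\binom{m-1}{j}\ell_{m-1}(V)$. When $V=(x_1,\ldots,x_m)^kH$, it is a direct sum of copies of $K(-k)$, and the last assertion follows.
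\end{proof}

Fix $0\leq i\leq n-2$, and put
\[
\gamma_s=\binom si+\binom s{n-2-i},\qquad
\psi(\kappa)=\sum_{s=0}^{n-2}\gamma_sN_s(\kappa).
\]
The function $\psi$ is nondecreasing and linear between consecutive integers. Since $\gamma_{n-2}>0$, it is strictly increasing when $n\geq3$.

\begin{Corollary}\label{step}
Every punctual monomial submodule $U$ satisfies
\[
\tau_i(U)\leq\tau_i(U:x_n)+\ell_{n-1}(U)\sum_{s=0}^{n-2}\gamma_s\ell_s(U).
\]
\end{Corollary}

\begin{proof}
Lemma \ref{sequences} gives $\tau_i(U)\leq\tau_i(U')+\dim_KX^i+\dim_KY^i$. Each $W_j$ has a composition series with factors $K$. We have $\dim_K\Ext^i_R(U_0,K)=\beta_i(U_0)$, and self-duality of the Koszul complex gives
\begin{equation}\label{koszul}
\Ext^i_R(K,M_0)\cong\Tor^R_{n-1-i}(K,M_0)(n-1).
\end{equation}
Hence, by \eqref{lengths},
\[
\dim_KX^i\leq\ell_{n-1}(U)\,\beta_i(U_0),\qquad
\dim_KY^i\leq\ell_{n-1}(U)\,\beta_{n-1-i}(M_0).
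\]
Now apply Lemma \ref{betti} to $U_0$, with $j=i$ and with $j=n-2-i$.
\end{proof}

\begin{Lemma}\label{powers}
For every $k\geq0$,
\[
\tau_i(\mm^kF)=r^2\sum_{j=1}^kN_{n-1}(j)\,\psi(j).
\]
\end{Lemma}

\begin{proof}
We may take $r=1$. We prove the formula by induction on $k$, for all $0\leq i\leq n-2$ at once. We show at the same time that $\Ext^i_S(\mm^k,S/\mm^k)$ is concentrated in total degree $-i-1$. The case $k=0$ is trivial.

Let $U=\mm^k$ with $k\geq1$, so that $U'=\mm^{k-1}$. Each $W_jz^j$ is a direct sum of copies of $K(-k+1)$, and $U_0$ has a linear resolution. So for every $a\geq0$ the group $X^a$ is concentrated in total degree $-a-1$. By \eqref{koszul}, the same holds for $Y^a$ when $a\leq n-2$. Moreover, the estimates for $X^i$ and $Y^i$ in the proof of Corollary \ref{step} are equalities. Thus
\[
\dim_KX^i+\dim_KY^i=N_{n-1}(k)\,\psi(k).
\]

It remains to check that the connecting maps in Lemma \ref{sequences} vanish. Let $a\leq n-2$. By induction $\Ext^a_S(U',M')$ lies in total degree $-a-1$, so its map to $X^{a+1}$ is zero. Also, $U'$ has a linear resolution and $M'$ vanishes in degrees $>k-2$. So $\Ext^{a+1}_S(U',M')$ lies in total degrees $\leq-a-2$, and the map to it from $Y^a$ is zero. Both assertions follow.
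\end{proof}

\section{Maximality of the powers of $\mm$}

We keep $0\leq i\leq n-2$ fixed. Let $E$ be the continuous function on $[0,\infty)$ with $E(0)=0$ and with slope $\psi(j)$ on the interval $[N_n(j-1),N_n(j)]$, for each integer $j\geq1$. By \eqref{pascal} this interval has length $N_{n-1}(j)$. So Lemma \ref{powers} reads
\begin{equation}\label{value}
\tau_i(\mm^kF)=r^2E(N_n(k)).
\end{equation}

\begin{Lemma}\label{numerical}
{\em (a)} The function $E$ is convex, and $E(x)+E(y)\leq E(x+y)$. This inequality is strict if $n\geq3$, $x,y>0$ and $x+y=N_n(k)$ with $k\geq2$.

{\em (b)} If $0\leq y\leq N_{n-1}(\kappa)$, then
\[
E(N_n(\kappa)-y)+y\,\psi(\kappa)\leq E(N_n(\kappa)).
\]
\end{Lemma}

\begin{proof}
(a) The slopes of $E$ are nondecreasing and $E(0)=0$. If $n\geq3$ and $k\geq2$, then $E$ is not linear on $[0,N_n(k)]$. Hence it lies strictly below its chord in the interior of that interval.

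(b) The left side is convex in $y$, and the case $y=0$ is trivial. So we may assume $y=N_{n-1}(\kappa)$. Write $\kappa=k+u$ with $k$ an integer and $0\leq u<1$, and put $A=N_{n-1}(k)$ and $A'=N_{n-1}(k+1)$. Then
\[
y=uA'+(1-u)A,\qquad N_n(\kappa)=N_n(k)+uA'.
\]
Therefore
\[
E(N_n(\kappa))-E(N_n(\kappa)-y)=uA'\psi(k+1)+(1-u)A\,\psi(k).
\]
(For $k=0$ we have $A=0$.) This exceeds $y\,\psi(\kappa)$ by
\[
u(1-u)(A'-A)\bigl(\psi(k+1)-\psi(k)\bigr)\geq0.\qedhere
\]
\end{proof}

If $U$ has finite colength, then $F/U=\bigoplus_pF/U^{(p)}$, where $U^{(p)}$ is the primary component of $U$ at the point $p$. Since Ext commutes with localization,
\begin{equation}\label{additive}
\ell(U)=\sum_p\ell(U^{(p)}),\qquad\tau_i(U)=\sum_p\tau_i(U^{(p)}).
\end{equation}

\begin{Theorem}\label{bound}
Every submodule $U\subset F$ of finite colength satisfies
\[
\tau_i(U)\leq r^2E(\ell(U)/r).
\]
\end{Theorem}

\begin{proof}
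We use induction on $\ell(U)$, the case $\ell(U)=0$ being trivial. By \eqref{additive}, Lemma \ref{numerical}(a) and a translation, we may assume that $U$ is punctual. By Lemma \ref{shifting} we may assume that it is shifted.

Write $\ell(U)=rN_n(\kappa)$ and $\ell_{n-1}(U)=ry$. Then $y>0$. Corollary \ref{sections} gives $y\leq N_{n-1}(\kappa)$ and
\begin{equation}\label{slope}
\sum_{s=0}^{n-2}\gamma_s\ell_s(U)\leq r\psi(\kappa).
\end{equation}
The submodule $U:x_n$ has colength $r(N_n(\kappa)-y)<\ell(U)$. It need not be shifted, but the induction hypothesis applies to it. By Corollary \ref{step} and Lemma \ref{numerical}(b),
\[
\tau_i(U)\leq r^2E(N_n(\kappa)-y)+r^2y\,\psi(\kappa)\leq r^2E(N_n(\kappa)).\qedhere
\]
\end{proof}

\begin{Theorem}\label{main}
Let $K$ be any field, and let $U\subset F$ have colength $r\binom{n+k-1}{n}$. Then
\[
\tau_i(U)\leq\tau_i(\mm^kF)
\]
for all $i$. If $K$ is algebraically closed, $n\geq3$, $k\geq2$, and equality holds for some $0\leq i\leq n-2$, then $U=\mm_p^kF$ for some $p$.
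\end{Theorem}

\begin{proof}
For $i\leq n-2$ the inequality is Theorem \ref{bound} combined with \eqref{value}. Since $U$ has projective dimension at most $n-1$, both sides vanish for $i\geq n$. For the same reason,
\[
\Ext^{n-1}_S(U,F/U)\cong\Ext^n_S(F/U,S)\otimes_SF/U.
\]
The first factor has length $\ell(U)$ and the second has $r$ generators, so $\tau_{n-1}(U)\leq r\ell(U)$. For $U=\mm^kF$ the first factor is killed by $\mm^k$, and equality holds.

Now suppose that $n\geq3$, $k\geq2$, and that equality holds for some $i\leq n-2$. By \eqref{additive}, Theorem \ref{bound} and the strict part of Lemma \ref{numerical}(a), the support of $F/U$ is a single point. Translate it to the origin. The submodule $U^c$ of Lemma \ref{shifting} also attains equality.

If $U^c\neq\mm^kF$, then $\ell_{n-2}(U^c)<rN_{n-2}(k)$ by Corollary \ref{sections}. As $\gamma_{n-2}>0$, inequality \eqref{slope} is strict for $U^c$. Then so is the conclusion of Theorem \ref{bound}, a contradiction. Hence $U^c=\mm^kF$, and Lemma \ref{shifting} gives $U=\mm^kF$.
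\end{proof}

\begin{Corollary}\label{conjecture}
Let $K$ be any field, and let $I\subset S$ have colength $\binom{n+k-1}{n}$. Then
\[
\dim_K\Hom_S(I,S/I)\leq\binom{n+k-1}{n-1}\binom{n+k-2}{n-1},
\]
and equality holds for $I=\mm^k$.
\end{Corollary}

\begin{proof}
For $i=0$ and an integer $j\geq1$, identity \eqref{pascal} gives
\[
\psi(j)=N_{n-2}(j+1)+N_{n-2}(j)=N_{n-1}(j+1)-N_{n-1}(j-1).
\]
The sum in Lemma \ref{powers} therefore telescopes to $N_{n-1}(k+1)N_{n-1}(k)$. Apply Theorem \ref{main} with $r=1$.
\end{proof}

\section{Behavior at other colengths}

How much of Theorem \ref{main} survives when the colength is not of the form $N_n(k)$? Let $r=1$, $n\geq3$ and $0\leq i\leq n-2$, with $K$ algebraically closed. Write $\mu_i(\ell)$ for the maximum of $\tau_i(I)$ over all ideals $I$ of colength $\ell$.

Brian\c con and Iarrobino \cite{BI} showed that $\dim\Hilb^\ell(\mathbb A^n)$ has order of growth $\ell^{2-2/n}$. For the tangent spaces we obtain the exact leading constant.

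\begin{Corollary}\label{asymptotic}
For fixed $n$ and $\ell\to\infty$,
\[
\dim\Hilb^\ell(\mathbb A^n)\leq\mu_0(\ell)=\left(\frac{(n!)^{2-2/n}}{((n-1)!)^2}+o(1)\right)\ell^{2-2/n}.
\]
\end{Corollary}

\begin{proof}
Adding a reduced point outside the support shows, by \eqref{additive}, that $\mu_0$ is increasing. So $N_n(k)\leq\ell\leq N_n(k+1)$ implies $\tau_0(\mm^k)\leq\mu_0(\ell)\leq\tau_0(\mm^{k+1})$. Finally, $N_n(k)\sim k^n/n!$, and $\tau_0(\mm^k)\sim k^{2n-2}/((n-1)!)^2$ by Corollary \ref{conjecture}.
\end{proof}

One step beyond $N_n(k)$, the bound of Theorem \ref{bound} is no longer attained, and a maximizer may have disconnected support.

\begin{Theorem}\label{plusone}
For every $k\geq0$,
\[
\mu_i(N_n(k)+1)=\tau_i(\mm^k)+\binom n{i+1}.
\]
This value is attained by $\mm^k\cap\mm_p$ for any $p\neq0$. For $k\geq1$ it is smaller than $E(N_n(k)+1)$.
\end{Theorem}

\begin{proof}
Put $D=N_n(k)$. We have $E(1)=\psi(1)=\binom n{i+1}$, so the stated value is $E(D)+E(1)$. It is attained by $\mm^k\cap\mm_p$, by \eqref{value} and \eqref{additive}. For $k\geq1$ it is smaller than $E(D+1)=E(D)+\psi(k+1)$.

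We prove the upper bound by induction on $k$. The case $k=0$ is clear. Let $k\geq1$ and $\ell(I)=D+1$. If the support of $S/I$ has at least two points, split it into two nonempty parts, of lengths $\ell'$ and $\ell''$. Theorem \ref{bound} and convexity give
\[
\tau_i(I)\leq E(\ell')+E(\ell'')\leq E(D)+E(1).
\]

Otherwise we may assume, by Lemma \ref{shifting}, that $I$ is shifted. We have $D+1=N_n(\kappa)$ with $\kappa=k+1/N_{n-1}(k+1)$, and $N_s(\kappa)<N_s(k)+1$ for $s\leq n-1$. Corollary \ref{sections} therefore gives $\ell_s(I)\leq N_s(k)$ for $s\leq n-1$. Put $y=\ell_{n-1}(I)\geq1$.

Suppose first that $y=N_{n-1}(k)$. Then $I:x_n$ has colength $N_n(k-1)+1$. By Corollary \ref{step} and induction,
\[
\tau_i(I)\leq E(N_n(k-1))+E(1)+N_{n-1}(k)\psi(k)=E(D)+E(1).
\]

Suppose now that $y<N_{n-1}(k)$. The colength $D+1-y$ of $I:x_n$ lies between $N_n(k-1)$ and $D$, so
\[
\tau_i(I:x_n)\leq E(D)-(y-1)\psi(k).
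\]
Apply Corollary \ref{sections} to $I\cap R$, which has colength $y$. It gives $1\leq\ell_s(I)\leq N_s(k)-1$ for $1\leq s\leq n-2$. Since also $\ell_s(I)\leq y$,
\[
y\bigl(N_s(k)-\ell_s(I)\bigr)\geq\ell_s(I)\bigl(N_s(k)-\ell_s(I)\bigr)\geq N_s(k)-1.
\]
For $s=0$ all three terms vanish. Multiplying by $\gamma_s$ and summing over $s$ yields
\[
y\sum_{s=0}^{n-2}\gamma_s\ell_s(I)\leq(y-1)\psi(k)+\psi(1).
\]
Corollary \ref{step} now gives $\tau_i(I)\leq E(D)+E(1)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BI} J. Brian\c con and A. Iarrobino, Dimension of the punctual Hilbert scheme, {\em J. Algebra} {\bf 55} (1978), 536--544.

\bibitem{EK} S. Eliahou and M. Kervaire, Minimal resolutions of some monomial ideals, {\em J. Algebra} {\bf 129} (1990), 1--25.

\bibitem{Fog} J. Fogarty, Algebraic families on an algebraic surface, {\em Amer. J. Math.} {\bf 90} (1968), 511--521.

\bibitem{Green} M. Green, Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann, in {\em Algebraic Curves and Projective Geometry}, Lecture Notes in Math. 1389, Springer, 1989, 76--86.

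\bibitem{Hai} M. Haiman, $t,q$-Catalan numbers and the Hilbert scheme, {\em Discrete Math.} {\bf 193} (1998), 201--224.

\bibitem{Jel} J. Jelisiejew, Open problems in deformations of Artinian algebras, Hilbert schemes and around, preprint, 2023.

\bibitem{MR} O. Mackenzie and F. Rezaee, A proof of the Brian\c con--Iarrobino conjecture in three dimensions, preprint, 2025.

\bibitem{MS} E. Miller and B. Sturmfels, {\em Combinatorial Commutative Algebra}, Graduate Texts in Math. 227, Springer, 2005.

\bibitem{MH} S. Murai and T. Hibi, Algebraic shifting and graded Betti numbers, arXiv preprint, March 2005.

\bibitem{RS} R. Ramkumar and A. Sammartano, On the tangent space to the Hilbert scheme of points in $\mathbb P^3$, {\em Trans. Amer. Math. Soc.} {\bf 375} (2022), 6179--6203.

\bibitem{Rez} F. Rezaee, Conjectural criteria for the most singular points of the Hilbert schemes of points, preprint, 2023.

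\bibitem{St} B. Sturmfels, Four counterexamples in combinatorial algebraic geometry, {\em J. Algebra} {\bf 230} (2000), 282--294.

\bibitem{Valla} G. Valla, On the Betti numbers of perfect ideals, {\em Compositio Math.} {\bf 91} (1994), 305--319.
\end{thebibliography}

\end{document}
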